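\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\att}{\operatorname{att}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\li}{\operatorname{li}}
\newcommand{\e}{\epsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[The prime geodesic theorem in higher dimensions]{On the error term in the prime geodesic theorem for hyperbolic manifolds of dimension at least four}
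\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed oriented hyperbolic manifold of dimension $d+1$. The Selberg trace formula gives the prime geodesic theorem on $M$ with error term $O(x^{d-d/(2d+2)})$. We prove that this exponent can be lowered whenever $\dim M\geq 4$: the error term is
\[ O\big(x^{d-d^{2}/(2d^{2}+d+2)+\e}\big). \]
For four-manifolds, the exponent drops from $21/8$ to $60/23$. No arithmetic assumption is made on $M$.

The proof treats the count of closed geodesics as an incidence problem and splits it into blocks of scales. An elementary estimate loses nothing on any block, and an average over the frequency gives a gain on one of them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $M=\Gamma\backslash\Hy^{d+1}$ be a closed oriented hyperbolic manifold. The non-trivial conjugacy classes $[g]$ of $\Gamma$ correspond to the oriented closed geodesics of $M$. Write $\ell(g)$ for the length of the geodesic, and $\ell_0(g)$ for the length of the underlying primitive geodesic. Put
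\[ \Psi(x):=\sum_{[g]\,:\,\ell(g)\leq\log x}\ell_0(g), \]
and let $\pi(x)$ be the number of primitive classes with $\ell(g)\leq \log x$. The Laplace eigenvalues of $M$ below $d^2/4$ are written as $s_j(d-s_j)$, with $s_j\in(d/2,d]$. Our aim is the following theorem.

\begin{thm}\label{main}
Assume that $d\geq3$, and let
\[ \vartheta:=\frac{d^2}{2d^2+d+2}. \]
Then, for every $\e>0$,
\[ \Psi(x)=\sum_{j}\frac{x^{s_j}}{s_j}+O_{M,\e}\big(x^{d-\vartheta+\e}\big). \]
Consequently, $\pi(x)=\sum_j\li(x^{s_j})+O_{M,\e}(x^{d-\vartheta+\e})$.
\end{thm}

The classical estimate has $d/(2d+2)$ in place of $\vartheta$, and $\vartheta>d/(2d+2)$ exactly when $d>2$. Taking differences in Theorem \ref{main} gives information about short intervals in the length spectrum.

\begin{cor}\label{short}
Assume that $d\geq3$, and fix $0<\theta<\vartheta$. As $t\to\infty$, the number of primitive oriented closed geodesics with length in $(t,t+e^{-\theta t}]$ is asymptotic to $e^{(d-\theta)t}/t$. In particular, the multiplicity of the length $t$ is $O(e^{(d-\theta)t})$.
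\end{cor}

Both statements are consequences of one mean value estimate. In it, $\langle\cdot,\cdot\rangle$ is the Lorentz form, $\hat\xi:=(1,\xi)$ for $\xi\in S^d$, and $\omega^{\pm}\in S^d$ are the two ends of the element $\omega\in\Gamma$. Shells and admissible weights are defined in Section \ref{s:prelim}.

\begin{thm}\label{technical}
Let $d\geq1$, let $a$ be sufficiently large, and assume that
\[ e^{a}\leq R\quad\text{and}\quad e^{L/2}\leq R\leq e^{L}. \]
Let $\{W_\gamma\}$ be admissible weights of depth $a$, and put
\[ F_r(\xi,\eta):=\sum_{\gamma}W_\gamma(\xi,\eta)\,\langle\gamma\hat\xi,\hat\eta\rangle^{ir},\qquad \xi,\eta\in S^d. \]
If $\Omega\subset\Gamma$ is a shell of radius $L$, then
\begin{equation}\label{mv}
\frac1R\int_R^{2R}\sum_{\omega\in\Omega}|F_r(\omega^+,\omega^-)|^2\,dr\lesssim(\log R)^2\,e^{da}\Big(e^{dL}+R^{2d}\cdot\frac{e^a}{R}\Big).
\end{equation}
\end{thm}

Orthogonality alone bounds the left side of \eqref{mv} by $e^{da}R^{2d}$, and that bound reproduces the classical error term.

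\begin{remark}
For $d=2$, the number $\vartheta$ equals the classical value $1/3$. We obtain no improvement of the prime geodesic theorem for surfaces or three-manifolds. We do not expect the exponent in Theorem \ref{main} to be optimal.
\end{remark}

\subsection{Background on the prime geodesic theorem}

For surfaces, the error exponent $3/4$ goes back to Selberg's trace formula \cite{Sel} and the work of Huber \cite{Hub}; see also Randol \cite{Ran77}. Higher dimensions were treated by Gangolli \cite{Gan} and DeGeorge \cite{DeG}, and three-manifolds of finite volume by Sarnak \cite{Sar}, with exponent $5/3$. In dimension $d+1$, the trace formula and Weyl's law give
\begin{equation}\label{classical}
\Psi(x)=\sum_j\frac{x^{s_j}}{s_j}+O\big(x^{d-d/(2d+2)}\big).
\end{equation}
The exponent $3d/4$ was stated in \cite{Park}, but was later corrected to the one in \eqref{classical}. See Avdispahi\'c and \v Sabanac \cite{AS}, who also lower the exponent outside a set of finite logarithmic measure.

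The proof of \eqref{classical} estimates the sums $\sum_{r_j\leq R}x^{ir_j}$, where $d^2/4+r_j^2$ are the eigenvalues, by the number of terms. It is an old problem to do better. Iwaniec \cite{Iwa} succeeded for the modular surface, and his exponent was lowered in several later works, including \cite{LS,SY}. Koyama \cite{Koy} treated compact arithmetic surfaces, and Balkanova, Chatzakos, Cherubini, Frolenkov and Laaksonen \cite{BCCFL} treated the Picard manifold. These results depend on arithmetic tools, such as Kloosterman sums and $L$-functions.

To our knowledge, Theorem \ref{main} is the first power saving over \eqref{classical} which holds for all large $x$ and all closed hyperbolic manifolds of a given dimension.

\subsection{Connections with incidence geometry}

The length of the closed geodesic associated with a product $\gamma\omega$ is essentially $\log\tr(\gamma\omega)$, and the trace is bilinear in $(\gamma,\omega)$. Counting lengths in a short interval is therefore a problem about approximate incidences between points and hyperplanes. The estimate \eqref{classical} corresponds to the elementary $L^2$ bound for such incidences.

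Our approach resembles the way Orponen and Shmerkin \cite{OS} improved the elementary bound for Furstenberg sets in the plane. They divide the scales into blocks, in such a way that the elementary estimates recombine without loss. They then choose the blocks so that some of them carry extra structure, which yields a gain.

In \cite{OS}, the gain ultimately comes from Bourgain's projection theorem. Here it comes from a simpler source, a transversality estimate averaged over one parameter, as in Kaufman's projection theorem \cite{Kau}. Proposition \ref{product} below is also related to fractal uncertainty principles for the hyperbolic phase. Those have been connected with additive energy by Dyatlov and Zahl \cite{DZ}, and with sum-product and projection theorems by Bourgain and Dyatlov \cite{BD} and by Cohen and Dyatlov \cite{CD}. Cutting long words into subwords and applying Cauchy--Schwarz also plays a central role in \cite{BD}.

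\subsection{Proof strategy}

Let $t=\log x$. We cut each closed geodesic of length about $t$ into a short piece $\gamma$ of length $a$ and a long piece $\omega$ of length $L=t-a$. The frequencies $r\sim R$ then contribute to $\Psi(x)$ at most the average of
\[ \sum_{\omega}|F_r(\omega^+,\omega^-)|. \]
Cauchy--Schwarz and orthogonality bound this by $e^{dt/2}R^d$, which is also what Weyl's law gives. This bound does not depend on $a$, so we are free to move the cut.

Travelling for time $\tau$ along a geodesic determines its endpoint to accuracy $e^{-\tau}$. Thus pieces of a geodesic correspond to blocks of scales on $S^d$. The function $F_r$ is roughly constant at scale $1/R$, so it only sees the first and the last $\log R$ units of $\omega$. We choose $a$ so that these two parts overlap. Once the overlap is fixed, the two ends of $\omega$ vary independently, and each is confined to a sparse set. This reduces matters to a mean value estimate for $F_r$ on a product $Y\times Y'$ of two sparse sets.

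To prove that estimate, we split the scales between $1/R$ and $1$ at $1/A$, where $A=Re^{-a}$. Below $1/A$ we use orthogonality, separately in the two variables, and lose nothing. Above $1/A$, averaging in $r$ confines each off-diagonal term of $|F_r|^2$ to the $1/A$-neighbourhood of a hypersurface. This produces the factor $1/A=e^a/R$ in \eqref{mv}.

For a gain, we need both $A\gg1$ and $L<2\log R$. These conditions are compatible when $t<3\log R$. The critical frequency in \eqref{classical} satisfies $t=(2+2/d)\log R$, which explains the assumption $d\geq3$.

Section \ref{s:prelim} collects facts from hyperbolic geometry and a smoothed form of \eqref{classical}. In Section \ref{s:reduction}, we deduce Theorem \ref{main} from Theorem \ref{technical}. The product sets are constructed in Section \ref{s:blocks}, and the mean value estimate on them is proved in Section \ref{s:product}. Section \ref{s:proof} combines the two.

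\section{Preliminaries and the classical estimate}\label{s:prelim}

\subsection{Notation}

We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\leq CY$, and $X\sim Y$ if $X\lesssim Y\lesssim X$. The constant $C$ may depend on $\Gamma$, on $\e$, on fixed cutoff functions, and on the order of any derivative being estimated. The constants in the conclusion of a statement may depend on those in its hypotheses. They never depend on $t,a,L,R$ or $\delta$. The measure of a set $Y$ in $\R^d$ or $S^d$ is $|Y|$, and $\hat f(r)=\int f(v)e^{-irv}\,dv$ for functions on $\R$.

\subsection{Ends of group elements}

On $\R\times\R^{d+1}$, let $\langle v,w\rangle:=v_0w_0-v'\cdot w'$. We use the model
\[ \Hy^{d+1}=\{v:\langle v,v\rangle=1,\ v_0>0\},\qquad \cosh\operatorname{dist}(v,w)=\langle v,w\rangle, \]
with base point $o=(1,0)$. Thus $\Gamma$ is a torsion-free cocompact lattice in $SO_0(1,d+1)$. For $\xi,\eta\in S^d$, we have $\langle\hat\xi,\hat\eta\rangle=|\xi-\eta|^2/2$.

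For $g\in\Gamma$, put $|g|:=\operatorname{dist}(o,go)$. Define $g^+\in S^d$ by $go=(\cosh|g|,\sinh|g|\cdot g^+)$, and put $g^-:=(g^{-1})^+$. For $g=1$, these points are arbitrary. The Cartan decomposition gives
\begin{equation}\label{cartan}
gv=\tfrac12e^{|g|}\,\langle v,\widehat{g^-}\rangle\,\widehat{g^+}+E_gv,\qquad \|E_g\|\lesssim1.
\end{equation}
An element $g\neq1$ has an attracting and a repelling fixed point $\att(g),\rep(g)\in S^d$. Its eigenvalues are $e^{\pm\ell(g)}$ and $d$ numbers of modulus one, so
\begin{equation}\label{trace}
\tr g=e^{\ell(g)}+O(1).
\end{equation}

A \emph{shell of radius $L$} is a set of elements $g\in\Gamma$ with $|g|=L+O(1)$. By comparing volumes, it has $\lesssim e^{dL}$ elements.

\begin{lemma}\label{geometry}
\leavevmode
\begin{enumerate}
\item[(i)] A ball of radius $e^{-L}$ in $S^d$ contains $g^+$ for only $O(1)$ elements $g$ of a given shell of radius $L$. The same is true for $g^-$.
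\item[(ii)] If $|g_1g_2|\geq|g_1|+|g_2|-O(1)$, then
\[ |(g_1g_2)^+-g_1^+|\lesssim e^{-|g_1|}\quad\text{and}\quad|(g_1g_2)^--g_2^-|\lesssim e^{-|g_2|}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
The law of cosines reads
\[ \cosh|g^{-1}g'|=\cosh(|g|-|g'|)+\tfrac12\sinh|g|\,\sinh|g'|\cdot|g^+-g'^+|^2. \]
In (i), it shows that any two of the elements satisfy $|g^{-1}g'|\lesssim1$, and $\Gamma$ is discrete. For (ii), apply it with $g=g_1$ and $g'=g_1g_2$. The statements about $g^-$ follow by taking inverses.
\end{proof}

\begin{definition}\label{admissible}
\emph{Admissible weights of depth $a$} are real functions $W_\gamma\in C^\infty(S^d\times S^d)$, indexed by a shell of radius $a$, with the following two properties. Their derivatives of each order $\geq 0$ are bounded uniformly in $\gamma$ and $a$, and $\langle\gamma\hat\xi,\hat\eta\rangle\sim e^a$ on the support of $W_\gamma$.
\end{definition}

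\subsection{The classical estimate}

We use the Selberg trace formula in the following form; see \cite[Chapter XI]{Cha}. Let $d^2/4+r_j^2$ run through the Laplace eigenvalues of $M$. If $\phi\in C_c^\infty(\R)$ is even, then
\begin{equation}\label{selberg}
\sum_j\hat\phi(r_j)=\operatorname{vol}(M)\int_\R\hat\phi(r)\mathrm{Pl}(r)\,dr+\sum_{[g]}\frac{\ell_0(g)\,\phi(\ell(g))}{e^{d\ell(g)/2}\det(I-e^{-\ell(g)}m_g)}.
\end{equation}
Here $m_g\in SO(d)$ is the holonomy, and the Plancherel density satisfies $|\mathrm{Pl}(r)|\lesssim(1+|r|)^d$. We also use the bound $\Psi(x)\lesssim x^d$, and Weyl's bound $\#\{j:|r_j|\leq R\}\lesssim R^{d+1}$ for $R\geq1$.

For $k\in C_c^\infty(-1,1)$, write
\[ \Psi[k](t):=\int\Psi(e^{t+v})k(v)\,dv\quad\text{and}\quad\tilde k(z):=\int e^{zv}k(v)\,dv. \]

\begin{lemma}\label{smoothed}
Let $d\geq2$ and $R\geq1$. Assume that $\|k\|_1\lesssim1$, and that $|\tilde k(z)|\lesssim(1+|z|/R)^{-d-2}$ for $\operatorname{Re}z=d/2$. Then, for large $t$,
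\[ \Psi[k](t)=\sum_j\frac{e^{s_jt}}{s_j}\,\tilde k(s_j)+O\big(e^{dt/2}R^d+e^{(d-1)t}\big). \]
\end{lemma}

\begin{proof}
Let $K(\ell):=\int_{v\geq\ell-t}k(v)\,dv$, so that $\Psi[k](t)=\sum_{[g]}\ell_0(g)K(\ell(g))$. Fix a smooth function $\chi_0$ which vanishes near $0$ and equals $1$ from the length of the shortest closed geodesic onwards. Apply \eqref{selberg} to the even function with $\phi(\ell)=e^{d\ell/2}\chi_0(\ell)K(\ell)$ for $\ell>0$. The determinants are $1+O(e^{-\ell(g)})$ and are bounded below. Hence the last sum in \eqref{selberg} equals $\Psi[k](t)+O(e^{(d-1)t})$.

We have $\hat\phi(r)=J(d/2+ir)+J(d/2-ir)$, where
\[ J(z):=\int_0^\infty e^{z\ell}\chi_0(\ell)K(\ell)\,d\ell=\frac1z\Big(e^{zt}\tilde k(z)-\tilde k(0)\int_0^\infty e^{z\ell}\chi_0'(\ell)\,d\ell\Big). \]
An eigenvalue below $d^2/4$ therefore contributes $e^{s_jt}\tilde k(s_j)/s_j+O(e^{dt/2})$. For real $r$,
\[ |\hat\phi(r)|\lesssim e^{dt/2}(1+|r|)^{-1}(1+|r|/R)^{-d-2}. \]
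So the other eigenvalues and the Plancherel term contribute $O(e^{dt/2}R^d)$.
\end{proof}

Take $k$ to be a non-negative bump function of width $1/R$. Since $\Psi$ is monotone, the lemma gives
\begin{equation}\label{BT}
\sum_{[g]\,:\,|\ell(g)-t|\leq2/R}\ell_0(g)\lesssim\frac{e^{dt}}{R}+e^{dt/2}R^d+e^{(d-1)t}.
\end{equation}

\section{Reducing the main result to the mean value estimate}\label{s:reduction}

\subsection{Cutting a closed geodesic}

Fix a non-negative $\chi\in C_c^\infty(\Hy^{d+1})$ with $\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}z)\equiv1$. For $a\geq1$ and $\gamma\in\Gamma$, define
\begin{equation}\label{weights}
W_\gamma(\xi,\eta):=\int_\R\chi(z(\tau))\,\chi(\gamma^{-1}z(\tau+a))\,d\tau\geq0,
\end{equation}
where $z(\tau)$ is the unit speed geodesic from $\eta$ to $\gamma\xi$. If $\eta=\gamma\xi$, put $W_\gamma(\xi,\eta):=0$.

\begin{lemma}\label{cut}
The non-zero functions $W_\gamma$ are admissible weights of depth $a$. If $f$ is bounded and compactly supported, then
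\begin{equation}\label{unfold}
\sum_{[g]}\ell_0(g)f(\ell(g))=\sum_{\gamma,\omega\in\Gamma\,:\,\gamma\omega\neq1}W_\gamma\big(\att(\omega\gamma),\rep(\gamma\omega)\big)\,f(\ell(\gamma\omega)).
\end{equation}
\end{lemma}

\begin{proof}
Write $b:=\langle\gamma\hat\xi,\hat\eta\rangle$. We may parametrise the geodesic so that
\begin{align*}
\sqrt2\,z(\tau)&=e^{\tau}b^{-1}\gamma\hat\xi+e^{-\tau}\hat\eta,\\
\sqrt2\,\gamma^{-1}z(\tau+a)&=e^{\tau+a}b^{-1}\hat\xi+e^{-\tau-a}\gamma^{-1}\hat\eta.
\end{align*}
Suppose that the integrand in \eqref{weights} is non-zero. Then both vectors are bounded, and $|\gamma|=a+O(1)$. Their zeroth coordinates show that $e^{-\tau}\lesssim1$ and $e^{\tau+a}\lesssim b$. Pairing the first vector with $\hat\eta$ and the second with $\hat\xi$ shows that $e^\tau\lesssim1$ and $b\lesssim e^{\tau+a}$. Hence $\tau=O(1)$ and $b\sim e^a$. The matrices $e^{-a}\gamma^{\pm1}$ are bounded, so both vectors have bounded derivatives in $(\xi,\eta)$ wherever the integrand is non-zero. This proves admissibility.

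The centraliser of $g\neq1$ is generated by the underlying primitive element. Unfolding therefore gives
\[ \sum_{[g]}\ell_0(g)f(\ell(g))=\sum_{g\neq1}f(\ell(g))\int_\R\chi(z_g(\tau))\,d\tau, \]
where $z_g$ is the axis of $g$, running from $\rep(g)$ to $\att(g)$. Insert the factor $\sum_\gamma\chi(\gamma^{-1}z_g(\tau+a))=1$ and write $g=\gamma\omega$. Since $\gamma^{-1}\att(\gamma\omega)=\att(\omega\gamma)$, we obtain \eqref{unfold}.
\end{proof}

The next lemma replaces the fixed points in \eqref{unfold} by the ends of $\omega$. Put
\[ \tilde\ell(\gamma,\omega):=|\omega|+\log\big(\tfrac12\langle\gamma\widehat{\omega^+},\widehat{\omega^-}\rangle\big). \]

\begin{lemma}\label{approx}
Let $t=a+L$, with $L$ sufficiently large. Assume that one of the following holds:
\begin{enumerate}
\item[(a)] $W_\gamma(\att(\omega\gamma),\rep(\gamma\omega))\neq0$ and $|\ell(\gamma\omega)-t|\leq1$;
\item[(b)] $W_\gamma(\omega^+,\omega^-)\neq0$ and $|\tilde\ell(\gamma,\omega)-t|\leq1$.
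\end{enumerate}
Then $|\gamma|=a+O(1)$, $|\omega|=L+O(1)$, and
\[ |\ell(\gamma\omega)-\tilde\ell(\gamma,\omega)|+|\att(\omega\gamma)-\omega^+|+|\rep(\gamma\omega)-\omega^-|\lesssim e^{-L}. \]
\end{lemma}

\begin{proof}
The claim on $|\gamma|$ follows from Lemma \ref{cut}. In case (a), the points $o$, $\gamma o$ and $\gamma\omega o$ lie within distance $O(1)$ of three points of the axis of $\gamma\omega$, with parameters $\tau$, $\tau+a$ and $\tau+\ell(\gamma\omega)$. Hence $|\omega|=L+O(1)$. In case (b), this follows from $\langle\gamma\widehat{\omega^+},\widehat{\omega^-}\rangle\sim e^a$.

Applying \eqref{cartan} to $\omega$, we get
\[ \tr(\gamma\omega)=e^{\tilde\ell(\gamma,\omega)}+O(e^a). \]
One of $\ell:=\ell(\gamma\omega)$ and $\tilde\ell(\gamma,\omega)$ equals $t+O(1)$. By \eqref{trace}, they then differ by $O(e^{a-t})=O(e^{-L})$.

Let $v:=(1,\att(\omega\gamma))$. By \eqref{cartan} again,
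\[ e^\ell v=\omega\gamma v=c\,\widehat{\omega^+}+O(e^a) \]
for some scalar $c$. The zeroth coordinates give $c=e^\ell+O(e^a)$, so $v=\widehat{\omega^+}+O(e^{-L})$. The same argument applied to $\omega^{-1}\gamma^{-1}$ handles $\rep(\gamma\omega)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}, assuming Theorem \ref{technical}}

Let $0<\e<1/10$, and let $t$ be large. We choose
\[ a:=\frac{2\vartheta t}{d},\quad L:=t-a,\quad R_0:=e^{L/2},\quad R_1:=e^{\vartheta t},\quad R_*:=e^{\e t}R_0. \]
Since $d\geq3$ and $d/(2d+2)<\vartheta<1/2$, we have
\begin{equation}\label{ranges}
L\geq2t/3\quad\text{and}\quad e^a\leq R_0\leq R_1\leq e^{\e t}R_1\leq e^L.
\end{equation}
The definitions of $a$ and $\vartheta$ also give
\begin{equation}\label{balance}
e^{dt/2}R_0^d=\frac{e^{dt}}{R_1}\quad\text{and}\quad e^{-da}=R_1^{2d-1}e^{a-dt}=R_1^{-2}.
\end{equation}

Fix $\rho,\rho_*\in C_c^\infty(-\frac12,\frac12)$, both real and with integral one. We require that $\rho\geq0$, and that the moments of $\rho_*$ of orders $1,\ldots,m$ vanish, where $m>1/\e$. Put $k(v):=R_1\rho(R_1v)$ and $k_*(v):=R_*\rho_*(R_*v)$. We will estimate the two terms in
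\[ \Psi[k](t)=\Psi[k*k_*](t)+\Psi[k-k*k_*](t). \]

\subsubsection*{Low frequencies}
We have $\tilde k(s_j)\tilde k_*(s_j)=1+O(R_1^{-1})$. Lemma \ref{smoothed} with $R=R_*$, together with \eqref{balance}, yields
\begin{equation}\label{low}
\Psi[k*k_*](t)=\sum_j\frac{e^{s_jt}}{s_j}+O\big(e^{(d-\vartheta+d\e)t}\big).
\end{equation}

\subsubsection*{High frequencies}
The second term equals $\sum_{[g]}\ell_0(g)f(\ell(g))$, where
\[ f(\ell):=\int_{v\geq\ell-t}(k-k*k_*)(v)\,dv. \]
This function is supported in $\{|\ell-t|\leq1/R_0\}$, and it satisfies
\begin{equation}\label{fhat}
|f|\lesssim1,\qquad|f'|\lesssim R_1,\qquad|\hat f(r)|=\frac{|\hat\rho(r/R_1)|\,|1-\hat\rho_*(r/R_*)|}{|r|}.
\end{equation}
Apply \eqref{unfold}, and use Lemma \ref{approx} to replace each summand by
\[ W_\gamma(\omega^+,\omega^-)f(\tilde\ell(\gamma,\omega)). \]
Only $O(e^{dt})$ pairs $(\gamma,\omega)$ are involved, and $\omega$ lies in a shell $\Omega$ of radius $L$.

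We first change the argument of $f$, keeping the original weights. This only affects terms with $|\ell(\gamma\omega)-t|\leq2/R_0$. By \eqref{unfold}, \eqref{BT} and \eqref{balance}, the total weight of these terms is $\lesssim e^{dt}/R_0$. So the error is
\[ \lesssim R_1e^{-L}\cdot\frac{e^{dt}}{R_0}=e^{dt+\vartheta t-3L/2}\leq e^{(d-\vartheta)t}. \]
Changing the arguments of $W_\gamma$ then costs $O(e^{dt-L})$, which is also acceptable. By Fourier inversion,
\begin{equation}\label{high}
|\Psi[k-k*k_*](t)|\lesssim e^{(d-\vartheta)t}+\int_0^\infty|\hat f(r)|\,S(r)\,dr,
\end{equation}
where
\[ S(r):=\sum_{\omega\in\Omega}|F_r(\omega^+,\omega^-)|. \]

Trivially $S(r)\lesssim e^{dt}$. By \eqref{fhat} and the choice of $m$, the integral of $|\hat f|$ over the ranges $r\leq R_0$ and $r\geq e^{\e t}R_1$ is $O(e^{-t})$. These ranges are therefore negligible.

If $R_0\leq R\leq e^{\e t}R_1$, then \eqref{ranges} allows us to apply Theorem \ref{technical}. With Cauchy--Schwarz and \eqref{balance}, we get
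\begin{align*}
\Big(\frac1R\int_R^{2R}S(r)\,dr\Big)^2&\lesssim e^{dL}\cdot t^2e^{da}\big(e^{dL}+R^{2d-1}e^a\big)\\
&=t^2e^{2dt}\big(e^{-da}+R^{2d-1}e^{a-dt}\big)\lesssim t^2e^{2(d-\vartheta+d\e)t}.
\end{align*}
Since $|\hat f(r)|\lesssim1/r$, summing over $O(t)$ dyadic values of $R$ bounds \eqref{high} by $O(t^2e^{(d-\vartheta+d\e)t})$.

\subsubsection*{Removing the smoothing}
Together with \eqref{low}, this proves that
\[ \Psi[k](t)=\sum_j\frac{e^{s_jt}}{s_j}+O\big(t^2e^{(d-\vartheta+d\e)t}\big). \]
Here $k=k_t$ is non-negative, has integral one, and is supported in $\{|v|\leq e^{-\vartheta t}/2\}$. Put $t_\pm:=t\pm e^{-\vartheta t}$. Monotonicity gives
\[ \Psi[k_{t_-}](t_-)\leq\Psi(e^t)\leq\Psi[k_{t_+}](t_+). \]
Replacing $t_\pm$ by $t$ changes the main term by $O(e^{(d-\vartheta)t})$. Since $\e$ was arbitrary, the formula for $\Psi$ follows. Non-primitive classes contribute $O(x^{d/2+\e})$ to $\Psi(x)$, so partial summation gives the formula for $\pi$. \qed

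\section{Covering the endpoints by products of sparse sets}\label{s:blocks}

\begin{definition}\label{sparse}
Let $R\geq1$ and $R^{-d}\leq\nu\leq1$. A measurable subset $Y$ of $\R^d$ or $S^d$ is \emph{$(R,\nu)$-sparse} if
\[ |Y\cap B(z,\rho)|\lesssim\nu\rho^d+R^{-d} \]
for every ball $B(z,\rho)$.
\end{definition}

In particular, an $(R,\nu)$-sparse set of bounded diameter has measure $\lesssim\nu$. The following lemma is where we use that the two visible parts of $\omega$ overlap.

\begin{lemma}\label{cover}
Let $e^{L/2}\leq R\leq e^L$ and $\nu:=e^{dL}R^{-2d}$. Let $\Omega$ be a shell of radius $L$. Then there are an index set $\cU$ with $\#\cU\lesssim1/\nu$, and $(R,\nu)$-sparse sets $Y_u,Y_u'\subset S^d$ for $u\in\cU$, such that
\[ \sum_{\omega\in\Omega}\mathbf 1_{B(\omega^+,C/R)\times B(\omega^-,C/R)}\lesssim\sum_{u\in\cU}\mathbf 1_{Y_u\times Y_u'}. \]
Here $C$ is any fixed constant.
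\end{lemma}

\begin{proof}
Write $T:=\log R$, so that $0\leq L-T\leq T\leq L$. For $\omega\in\Omega$, consider the geodesic ray from $o$ through $\omega o$, and its points at distances $L-T$ and $T$ from $o$. Since $M$ is compact, each of these points lies within distance $O(1)$ of $\Gamma o$. We obtain a factorisation $\omega=\alpha u\beta$ in $\Gamma$ with
\begin{gather*}
|\alpha|,|\beta|=L-T+O(1),\qquad|u|=2T-L+O(1),\\
|\alpha u|,|u\beta|=T+O(1).
\end{gather*}
Fix one such factorisation for each $\omega$, and let $\cU$ be the set of middle factors. Then $\#\cU\lesssim e^{d(2T-L)}=1/\nu$. Lemma \ref{geometry}(ii) gives
\begin{align}
\omega^+&=(\alpha u)^++O(1/R),&(\alpha u)^+&=\alpha^++O(e^{T-L}),\label{plus}\\
\omega^-&=(u\beta)^-+O(1/R),&(u\beta)^-&=\beta^-+O(e^{T-L}).\label{minus}
\end{align}

For $u\in\cU$, let $Y_u$ be the union of the balls $B((\alpha u)^+,C'/R)$, where $\alpha$ runs over the left factors which occur together with $u$. Define $Y_u'$ in the same way from the points $(u\beta)^-$. If $C'$ is large enough, then
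\[ B(\omega^+,C/R)\times B(\omega^-,C/R)\subset Y_u\times Y_u' \]
whenever $\omega$ has middle factor $u$.

By \eqref{plus} and Lemma \ref{geometry}(i), a ball of radius $\rho$ meets $\lesssim1+(\rho e^{L-T})^d$ of the balls forming $Y_u$. Each of these has measure $\lesssim R^{-d}$, so $Y_u$ is $(R,\nu)$-sparse. The same holds for $Y_u'$.

Finally, fix $u$ and a point $(\xi,\eta)$. If $\omega=\alpha u\beta$ satisfies $|\omega^+-\xi|,|\omega^--\eta|\leq C/R$, then \eqref{plus}, \eqref{minus} and Lemma \ref{geometry}(i) leave $O(1)$ choices for $\alpha$ and for $\beta$. This proves the stated inequality.
\end{proof}

\section{An improved mean value estimate on product sets}\label{s:product}

This section does not involve the group $\Gamma$. Let $R\geq2$ and $1/R\leq\delta\leq1$, and write
\[ A:=R\delta\geq1. \]
Let $\cG$ be a finite set. For each $\gamma\in\cG$, we are given points $x_\gamma,y_\gamma\in S^d$, a smooth real phase $\varphi_\gamma$ on $B(0,2)\times B(0,2)\subset\R^d\times\R^d$, and a smooth amplitude $w_\gamma$. We make the following assumptions, in which $\kappa$ denotes an arbitrary multi-index.
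\begin{itemize}
\item[(H1)] Each ball of radius $\delta$ contains $x_\gamma$ for $O(1)$ indices $\gamma$, and $y_\gamma$ for $O(1)$ indices $\gamma$. In particular, $\#\cG\lesssim\delta^{-d}$.
\item[(H2)] $\varphi_\gamma(\xi,\eta)=c_\gamma+p_\gamma(\xi)+q_\gamma(\eta)+\delta e_\gamma(\xi,\eta)$, where $c_\gamma$ is a constant and $|\partial^\kappa e_\gamma|\lesssim1$.
\item[(H3)] $|\nabla(p_\gamma-p_{\gamma'})|\gtrsim|x_\gamma-x_{\gamma'}|$ and $|\partial^\kappa(p_\gamma-p_{\gamma'})|\lesssim|x_\gamma-x_{\gamma'}|$. The same holds with $q,y$ in place of $p,x$.
\item[(H4)] $w_\gamma$ is supported in $B(0,\frac32)\times B(0,\frac32)\times[\frac12,3]$, and $|\partial^\kappa w_\gamma|\lesssim1$.
\end{itemize}

\begin{proposition}\label{product}
Assume \textup{(H1)--(H4)}, and let $Y,Y'\subset B(0,1)$ be $(R,\nu)$-sparse. Then
\[ \frac1R\int_\R\iint_{Y\times Y'}\Big|\sum_{\gamma\in\cG}w_\gamma(\xi,\eta,r/R)\,e^{ir\varphi_\gamma(\xi,\eta)}\Big|^2d\xi\,d\eta\,dr\lesssim(\log R)^2\,\delta^{-d}\Big(\nu^2+\frac\nu A\Big). \]
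\end{proposition}

The term $\delta^{-d}\nu^2$ is the size of the diagonal contribution. Orthogonality alone would give the bound $\delta^{-d}\nu$.

\subsection{The scales below $1/A$}

We separate scales with the operators
\[ D_\lambda:=(1-\lambda^{-2}\Delta)^{d+1}\quad\text{and}\quad P_\lambda:=D_\lambda^{-1},\qquad\lambda\geq1, \]
on $\R^d$. The operator $P_\lambda$ is convolution with $\lambda^dG(\lambda\,\cdot)$. Here the Bessel kernel $G$ is even, positive, bounded and exponentially decaying, and it has integral one. By Plancherel's theorem,
\begin{equation}\label{bernstein}
\|\partial^\kappa P_\lambda f\|_2\lesssim\lambda^{|\kappa|}\|f\|_2,\qquad|\kappa|\leq2d+2.
\end{equation}
Fix a real $\zeta\in C_c^\infty(B(0,2))$ which equals $1$ on $B(0,\frac32)$.

\begin{lemma}\label{bessel}
Let $r_0\sim R$, and put $U_\gamma f:=P_A(\zeta e^{ir_0p_\gamma}f)$. Then
\[ \sum_{\gamma\in\cG}\|U_\gamma f\|_2^2\lesssim\|f\|_2^2. \]
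The same holds for $V_\gamma f:=P_A(\zeta e^{ir_0q_\gamma}f)$.
\end{lemma}

\begin{proof}
It suffices to bound the norm of the operator matrix $(U_\gamma U_{\gamma'}^*)_{\gamma,\gamma'}$. Its entries have norm $O(1)$. Let $\sigma:=|x_\gamma-x_{\gamma'}|\geq\delta$. For $f_1,f_2\in L^2$,
\[ \int(U_\gamma U_{\gamma'}^*f_1)\,\overline{f_2}=\int e^{ir_0(p_\gamma-p_{\gamma'})}\,\zeta^2\,(P_Af_1)\,\overline{P_Af_2}. \]
We integrate by parts $d+1$ times, using (H3) and \eqref{bernstein}. This gives
\[ \|U_\gamma U_{\gamma'}^*\|\lesssim\Big(\frac{A}{R\sigma}\Big)^{d+1}=\Big(\frac\delta\sigma\Big)^{d+1}. \]
By (H1), these norms have bounded sums in $\gamma'$. Schur's test completes the proof.
\end{proof}

We will also need to know that a sparse set has little mass at low frequencies.

\begin{lemma}\label{lowpass}
If $Y\subset B(0,1)$ is $(R,\nu)$-sparse and $R\sigma\geq1$, then
\[ \|P_{R\sigma}\mathbf 1_Y\|_2^2\lesssim\nu(\nu+\sigma^d). \]
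\end{lemma}

\begin{proof}
Tile $\R^d$ by cubes of side $1/(R\sigma)$. By Definition \ref{sparse}, the relative density of $Y$ in each cube is $\lesssim\nu+\sigma^d$. The decay of $G$ then gives $\|P_{R\sigma}\mathbf 1_Y\|_\infty\lesssim\nu+\sigma^d$. Also $\|P_{R\sigma}\mathbf 1_Y\|_1=|Y|\lesssim\nu$.
\end{proof}

\subsection{Proof of Proposition \ref{product}}

After expanding the square, we have to bound the sum over $\gamma,\gamma'\in\cG$ of
\[ I(\gamma,\gamma'):=\frac1R\int_\R\iint_{Y\times Y'}w_\gamma\overline{w_{\gamma'}}\,e^{ir\psi}\,d\xi\,d\eta\,dr,\qquad\psi:=\varphi_\gamma-\varphi_{\gamma'}. \]
Let $C_0\geq20$ be a large constant. By (H1), there are $O(\delta^{-d})$ pairs for which $|x_\gamma-x_{\gamma'}|\leq C_0\delta$ or $|y_\gamma-y_{\gamma'}|\leq C_0\delta$. Each of them contributes $O(\nu^2)$, which is acceptable.

The other pairs fall into $O((\log R)^2)$ classes of the form
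\[ \sigma\leq|x_\gamma-x_{\gamma'}|<2\sigma,\qquad\sigma'\leq|y_\gamma-y_{\gamma'}|<2\sigma', \]
where $C_0\delta/2\leq\sigma,\sigma'\leq2$. Fix one class $\mathcal C$. By symmetry, we may assume that $\sigma\leq\sigma'$. It suffices to show that
\begin{equation}\label{goal}
\sum_{(\gamma,\gamma')\in\mathcal C}|I(\gamma,\gamma')|\lesssim\delta^{-d}\Big(\nu^2+\frac\nu A\Big).
\end{equation}
If $C_0$ is large enough, then (H2) and (H3) show that for pairs in $\mathcal C$,
\begin{equation}\label{gradients}
|\nabla_\xi\psi|\sim\sigma\quad\text{and}\quad|\nabla_\eta\psi|\sim\sigma'.
\end{equation}
Moreover, every derivative of $\psi$ of positive order is $O(\sigma')$, and it is $O(\sigma)$ if it involves $\xi$.

\subsubsection*{Step 1: averaging over a window of frequencies}
Put $\Lambda:=A/\sigma'\leq R/10$. Fix $\chi_1\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}\chi_1(\cdot-n)\equiv1$. Then
\begin{equation}\label{windows}
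I(\gamma,\gamma')=\frac\Lambda R\sum_{r_0\in\Lambda\Z}\iint_{Y\times Y'}K\,d\xi\,d\eta,
\end{equation}
where $K=K_{\gamma,\gamma',r_0}$ is the kernel
\[ K(\xi,\eta):=e^{ir_0\psi}\int\chi_1(v)\,(w_\gamma\overline{w_{\gamma'}})\Big(\xi,\eta,\frac{r_0+\Lambda v}R\Big)e^{iv\Lambda\psi}\,dv. \]
Only $O(R/\Lambda)$ values of $r_0$ contribute, and they all satisfy $r_0\sim R$. Fix one of them.

The integral over $v$ is a smooth function of $(\xi,\eta,\Lambda\psi)$, and its derivatives decay rapidly in the last variable. The derivatives of positive order of $\Lambda\psi$ and of $r_0\delta(e_\gamma-e_{\gamma'})$ are $O(A)$. Hence
\begin{equation}\label{form}
K(\xi,\eta)=e^{ir_0(p_\gamma-p_{\gamma'})(\xi)}\,e^{ir_0(q_\gamma-q_{\gamma'})(\eta)}\,k(\xi,\eta),
\end{equation}
where $k$ is supported in $B(0,\frac32)\times B(0,\frac32)$ and satisfies
\begin{equation}\label{symbol}
|\partial^\kappa k|\lesssim A^{|\kappa|}(1+\Lambda|\psi|)^{-2}.
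\end{equation}

\subsubsection*{Step 2: separating the scales}
Let $f:=P_{R\sigma}\mathbf 1_Y$. Integration by parts gives
\[ \iint_{Y\times Y'}K=\iint(D_{R\sigma}K)(\xi,\eta)\,f(\xi)\,\mathbf 1_{Y'}(\eta)\,d\xi\,d\eta, \]
where $D_{R\sigma}$ acts in $\xi$. The derivatives of $r_0(p_\gamma-p_{\gamma'})$ are $O(R\sigma)$, and $1\leq A\leq R\sigma$. So $D_{R\sigma}K$ is again of the form \eqref{form}, with a new function $k$ which has the same support property and satisfies \eqref{symbol}.

Let $k^\sharp$ be obtained by applying $D_A$ to this new $k$ in both variables. Then $k=(P_A\otimes P_A)k^\sharp$, and
\begin{equation}\label{sharp}
|k^\sharp|\lesssim(1+\Lambda|\psi|)^{-2}\,\mathbf 1_{B(0,3/2)\times B(0,3/2)}.
\end{equation}
Put
\[ f_{\gamma'}:=\zeta e^{-ir_0p_{\gamma'}}f\quad\text{and}\quad f'_{\gamma'}:=\zeta e^{-ir_0q_{\gamma'}}\mathbf 1_{Y'}. \]
Moving $P_A\otimes P_A$ onto the other factors, we arrive at
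\begin{equation}\label{separated}
\iint_{Y\times Y'}K=\iint k^\sharp(\xi,\eta)\,(U_\gamma f_{\gamma'})(\xi)\,(V_\gamma f'_{\gamma'})(\eta)\,d\xi\,d\eta.
\end{equation}

\subsubsection*{Step 3: the gain above the scale $1/A$}
For fixed $\xi$, the function $\psi(\xi,\cdot)/\sigma'$ has gradient $\sim1$ and bounded second derivatives. Therefore
\[ |\{\eta\in B(0,\tfrac32):|\psi(\xi,\eta)|\leq h\}|\lesssim h/\sigma',\qquad h>0. \]
The same holds for fixed $\eta$, with $\sigma$ in place of $\sigma'$. Recall that $\Lambda\sigma'=A$, and note that $\Lambda\sigma\geq A\sigma/2$. By \eqref{sharp},
\[ \sup_\xi\int|k^\sharp|\,d\eta\lesssim\frac1A\quad\text{and}\quad\sup_\eta\int|k^\sharp|\,d\xi\lesssim\min\Big\{1,\frac1{A\sigma}\Big\}. \]
Schur's test, applied to \eqref{separated}, gives
\[ \Big|\iint_{Y\times Y'}K\Big|\lesssim A^{-1/2}\min\{1,(A\sigma)^{-1/2}\}\,\|U_\gamma f_{\gamma'}\|_2\,\|V_\gamma f'_{\gamma'}\|_2. \]

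\subsubsection*{Step 4: summing over the pairs}
We apply Lemma \ref{bessel} for each fixed $\gamma'$, and then sum over $\gamma'$. With Lemma \ref{lowpass}, this gives
\[ \sum_{\gamma,\gamma'}\|U_\gamma f_{\gamma'}\|_2^2\lesssim\delta^{-d}\nu(\nu+\sigma^d)\quad\text{and}\quad\sum_{\gamma,\gamma'}\|V_\gamma f'_{\gamma'}\|_2^2\lesssim\delta^{-d}\nu. \]
By Cauchy--Schwarz,
\begin{align*}
\sum_{(\gamma,\gamma')\in\mathcal C}\Big|\iint_{Y\times Y'}K\Big|&\lesssim\delta^{-d}\nu\,A^{-1/2}\min\{1,(A\sigma)^{-1/2}\}\,(\nu^{1/2}+\sigma^{d/2})\\
&\lesssim\delta^{-d}\nu\Big(\frac{\nu^{1/2}}{A^{1/2}}+\frac{\sigma^{(d-1)/2}}{A}\Big)\lesssim\delta^{-d}\Big(\nu^2+\frac\nu A\Big).
\end{align*}
This bound is uniform in $r_0$. Inserting it into \eqref{windows} proves \eqref{goal}, and hence the proposition. \qed

\section{Proof of Theorem \ref{technical}}\label{s:proof}

Put $\delta:=e^{-a}$ and $\nu:=e^{dL}R^{-2d}$, and let $x_\gamma:=\gamma^-$ and $y_\gamma:=\gamma^+$. We first check that, in local coordinates, $F_r$ has the form considered in Section \ref{s:product}. Hypothesis (H1) is Lemma \ref{geometry}(i).

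By \eqref{cartan},
\begin{equation}\label{expansion}
\langle\gamma\hat\xi,\hat\eta\rangle=\tfrac18e^{|\gamma|}\,|\xi-x_\gamma|^2\,|\eta-y_\gamma|^2+\langle E_\gamma\hat\xi,\hat\eta\rangle.
\end{equation}
The last term is bounded, together with all its derivatives. Since $a$ is large and the weights are admissible, there is a constant $c>0$ such that $|\xi-x_\gamma|\geq c$ and $|\eta-y_\gamma|\geq c$ on the support of $W_\gamma$.

Choose finitely many smooth charts $B(0,2)\to S^d$ whose images have diameter at most $c/2$, and such that the images of $B(0,\frac12)$ cover $S^d$. We take these charts to extend smoothly to a slightly larger ball. Fix a pair of charts, one for $\xi$ and one for $\eta$, and work in these coordinates. Let $\cG$ be the set of those $\gamma$ for which $W_\gamma$ does not vanish identically on the product of the two charts. For $\gamma\in\cG$, we have $|\xi-x_\gamma|\geq c/2$ and $|\eta-y_\gamma|\geq c/2$ throughout this product. By \eqref{expansion}, the phase $\varphi_\gamma:=\log\langle\gamma\hat\xi,\hat\eta\rangle$ satisfies (H2), with
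\[ p_\gamma(\xi)=2\log|\xi-x_\gamma|\quad\text{and}\quad q_\gamma(\eta)=2\log|\eta-y_\gamma|. \]
The distances here are Euclidean distances between points of $S^d$.

The upper bounds in (H3) hold because $\log|\xi-x|$ is smooth away from the diagonal. For the lower bound, the spherical gradient of $\xi\mapsto2\log|\xi-x|$ equals
\[ -\frac{x-(\xi\cdot x)\xi}{1-\xi\cdot x}. \]
Up to sign, this is the stereographic projection of $x$ from $\xi$. The difference of the gradients for $x$ and $x'$ therefore has length
\[ \frac{2|x-x'|}{|x-\xi|\,|x'-\xi|}\geq\frac{|x-x'|}2. \]
This proves (H3).

Next, we replace the values $F_r(\omega^+,\omega^-)$ by integrals. Sobolev's inequality on a ball of radius $1/R$ in $\R^{2d}$ gives, for $z\in B(0,\frac12)\times B(0,\frac12)$,
\begin{equation}\label{sobolev}
|F_r(z)|^2\lesssim R^{2d}\sum_{|\kappa|\leq d+1}\int_{B(z,1/R)}|R^{-|\kappa|}\partial^\kappa F_r|^2.
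\end{equation}
On $B(0,1)\times B(0,1)$, and for $r\in[R,2R]$, we can write
\[ R^{-|\kappa|}\partial^\kappa F_r=\sum_{\gamma\in\cG}w_{\gamma,\kappa}(\xi,\eta,r/R)\,e^{ir\varphi_\gamma}. \]
The amplitudes $w_{\gamma,\kappa}$ are polynomials in $r/R$ whose coefficients have uniformly bounded derivatives. After multiplication by a fixed cutoff, which equals $1$ on $B(0,1)\times B(0,1)\times[1,2]$, they satisfy (H4).

We sum \eqref{sobolev} over those $\omega\in\Omega$ for which $z=(\omega^+,\omega^-)$ lies in the present copy of $B(0,\frac12)\times B(0,\frac12)$, and average over $r\in[R,2R]$. By Lemma \ref{cover}, the result is at most a constant times
\[ R^{2d}\sum_{|\kappa|\leq d+1}\sum_{u\in\cU}\frac1R\int_R^{2R}\iint_{Y_u\times Y_u'}|R^{-|\kappa|}\partial^\kappa F_r|^2\,d\xi\,d\eta\,dr. \]
Here $Y_u$ and $Y_u'$ are read in the charts and intersected with $B(0,1)$, so they remain $(R,\nu)$-sparse. Since $\#\cU\lesssim1/\nu$, Proposition \ref{product} bounds the last expression by
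\[ R^{2d}\cdot\frac1\nu\cdot(\log R)^2\,\delta^{-d}\Big(\nu^2+\frac\nu{R\delta}\Big)=(\log R)^2\,e^{da}\Big(e^{dL}+R^{2d}\cdot\frac{e^a}R\Big). \]
Summing over the finitely many pairs of charts gives \eqref{mv}. This proves Theorem \ref{technical}, and with it Theorem \ref{main}. \qed

\end{document}
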